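\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

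\title[Matrix coefficients without polynomial loss]{Estimates without polynomial loss for matrix coefficients of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bruno, Cowling, Nicola and Tabacco bounded the root-mean-square averages of all matrix coefficients of most irreducible unitary representations of $\mathrm{SL}(2,\R)$ by pure exponentials.
Cowling then treated all semisimple Lie groups, but his bound is a spherical function, and contains a polynomial factor that the $K$-finite coefficients often do not have.
We remove this loss for every irreducible unitary representation of every connected semisimple Lie group with finite centre, and find the exact order of the best bound when the representation is tempered.
The estimates hold on the closed Weyl chamber in real rank one and when no root has multiplicity one, and otherwise at any fixed distance from the walls of such roots.
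As an application, we prove the conjecture of Kazhdan and Yom Din on asymptotic Schur orthogonality for all these groups.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a noncompact connected semisimple Lie group with finite centre, and let $K$ be a maximal compact subgroup.
Given a unitary representation $\pi$ of $G$ on $\mathcal{H}_\pi$ and a matrix coefficient $u=\langle\pi(\cdot)\xi,\eta\rangle$, set
\[
\cA u(g)\coloneqq\Bigl(\int_K\int_K|u(kgk')|^2\dd k\dd k'\Bigr)^{1/2}.
\]
By the Cartan decomposition, the best bound for $\cA u$ that is valid for all vectors is described by
\[
\Phi_\pi(H)\coloneqq\sup\{\cA u(\exp H):\|\xi\|=\|\eta\|=1\},
\]
where $H$ lies in the closed positive Weyl chamber.
For irreducible $\pi$, we shall establish estimates of the shape
\begin{equation}\label{eq:basic}
\Phi_\pi(H)\le C\,\e^{(\lambda-\rho)(H)}\,\psi(H).
\end{equation}
Here $\rho$ is half the sum of the positive roots, $\lambda$ is the real part of the Langlands parameter of $\pi$, and $\psi$ is any nondecreasing weight for which each $K$-finite coefficient obeys such a bound with a constant of its own.

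The behaviour of the $K$-finite coefficients is known from the work of Harish-Chandra; see \cite{Knapp,Wallach}.
The difficulty in \eqref{eq:basic} is to obtain uniformity in the vectors.
Estimates of this kind were introduced by Bruno, Cowling, Nicola and Tabacco \cite{BCNT}.
They proved \eqref{eq:basic} with $\psi=1$ for the discrete series, the complementary series, and the principal series with nonzero parameter of $\mathrm{SL}(2,\R)$, and proposed extending their results to other groups.

Cowling \cite{Cowling} showed that $\Phi_\pi(H)\le\varphi_\lambda(\exp H)$ for every $G$, where $\varphi_\lambda$ is the positive spherical function with parameter $\lambda$.
As far as we know, this is the best general result to date.
By \cite{NPP},
\[
\varphi_\lambda(\exp H)\asymp\e^{(\lambda-\rho)(H)}\prod_\alpha(1+\alpha(H)),
\]
where $\alpha$ runs over the indivisible positive roots orthogonal to $\lambda$.
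All tempered representations therefore receive the same bound, with a polynomial factor of degree $n(n-1)/2$ for $\mathrm{SL}(n,\R)$ or $\mathrm{SL}(n,\C)$.
In particular, the principal and discrete series estimates of \cite{BCNT} are not recovered.

Our purpose is to remove this factor whenever the $K$-finite coefficients permit it; this is Theorem~\ref{thm:main}.
If the infinitesimal character of $\pi$ is regular, we may take $\psi=1$ with no further hypothesis.
This covers the discrete series, and the representations unitarily induced from discrete series with regular continuous parameter, for which $\Phi_\pi(H)\asymp\e^{-\rho(H)}$.
Theorem~\ref{thm:sharp} gives the exact order of $\Phi_\pi$ for every irreducible tempered $\pi$.

These statements need two qualifications.
First, they hold on the whole closed chamber if $G$ has real rank one or has no root of multiplicity one (for instance, if $G$ is complex).
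For the other groups, our constant grows like an arbitrarily small negative power of the distance from $H$ to the walls of the roots of multiplicity one, and on those walls we do not improve on \cite{Cowling}.
Second, our constants depend on $\pi$ in a way that we do not track, whereas this dependence is explicit in \cite{BCNT} and \cite{Cowling}.

The singularity at the walls is locally square-integrable, so it does not affect integrated estimates.
We use this to prove, for all the groups considered here, the asymptotic Schur orthogonality relations conjectured by Kazhdan and Yom Din \cite[Conjecture~1.2]{KYD}.
Beyond the classical case of the discrete series, they had verified the conjecture for the principal series of slowest decay and, using \cite{BCNT}, for $\mathrm{SL}(2,\R)$.
Aubert and La Rosa \cite{ALR} proved it for $K$-finite vectors.

The paper is organised as follows.
In Section 2 we state the main theorem and transfer it to an induced representation, using ideas from \cite{Herz,CHH,SW,Cowling}.
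In Section 3 we construct a Littlewood--Paley decomposition on $K$ with one parameter for each simple root; the methods there come from the theory of singular Radon transforms \cite{CNSW,Street,SS}.
In Section 4 we estimate the resulting pieces of a matrix coefficient, with a polynomial loss.
In Section 5 we remove the loss by means of differential equations, and discuss optimality.
Section 6 contains the application.

The letters $C$ and $\eps$ denote positive constants that may change from line to line.
We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$.
Constants may depend on $G$, on $\pi$ and on the number $\kappa$ below.
Implied constants, but not those in exponents, may also depend on $\psi$.
Finally, $0\in\N$.

\section{The main theorem}

\subsection{Notation}
Let $\theta$ be the Cartan involution, $\fr g=\fr k\oplus\fr p$ the Cartan decomposition, and $G=KAN$ an Iwasawa decomposition.
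Let $M$ be the centraliser of $A$ in $K$, and set $S\coloneqq AN$ and $\bar N\coloneqq\theta N$.
We write $g=\bk(g)\bs(g)$, where $\bk(g)\in K$, $\bs(g)\in\exp(\bh(g))N$ and $\bh(g)\in\fr a$.
Haar measures of compact groups are normalised.

Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\omega_1,\dots,\omega_r$ the dual basis of $\fr a$.
We identify $\fr a$ with $\R^r$ by means of the coordinates $H_i\coloneqq\alpha_i(H)$.
Inequalities, minima, the positive and negative parts $H_\pm\ge0$, and the sum of $H$ and a scalar are all understood coordinatewise, and $|H|\coloneqq\sum|H_i|$.
We set $a_H\coloneqq\exp H$ and $H^*\coloneqq-\Ad(w_0)H$, where $w_0\in K$ represents the longest element of the Weyl group.

Recall that $\rho\bh\ge0$ on $\bar N$, and that the map $x\mapsto\bk(gx)$ of $K$ has Jacobian $\e^{-2\rho\bh(gx)}$.
Harish-Chandra's estimate for $\varphi_0$ and Weyl group invariance give
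\begin{equation}\label{eq:HC}
\int_K\e^{-\rho\bh(a_Hx)}\dd x\lesssim(1+|H|)^C\,\e^{-\rho(H)-|H_-|}\qquad\forall H\in\fr a.
\end{equation}

Fix an irreducible unitary representation $\pi$.
By the Langlands classification and the description of the tempered representations \cite[Chapter~5]{Wallach}, $\pi$ is infinitesimally equivalent to a subrepresentation of $\Ind_Q^G(\sigma\otimes\e^\Lambda)$, where $Q=M_QA_QN_Q$ is a standard parabolic subgroup and $\sigma$ is in the discrete series of $M_Q$.
Here $\lambda'\coloneqq\operatorname{Re}\Lambda$ is conjugate under the Weyl group to the dominant functional $\lambda$, the real part of the Langlands parameter.
We have $\lambda=0$ if and only if $\pi$ is tempered.
Since $\pi$ is unitary, $\lambda(H^*)=\lambda(H)$; see \cite[Theorem~16.6]{Knapp}.
Hence Kostant's convexity theorem \cite{Kostant} yields
\begin{equation}\label{eq:Kostant}
|\lambda'\bh(a_Hx)|\le\lambda(H)\qquad\forall H\ge0\quad\forall x\in K.
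\end{equation}

A \emph{weight} is a positive function $\psi$ on the closed chamber such that
\[
\psi(H)\le\psi(H+Y)\le C(Y)\,\psi(H)\qquad\forall H,Y\ge0.
\]
For $H\ge0$, let $d(H)$ be the smallest of $1$ and those $H_i$ for which $\alpha_i$ or $2\alpha_i$ is a root of multiplicity one.
In estimates that involve $d(H)$, we assume that $d(H)>0$.

\begin{theorem}\label{thm:main}
Let $\psi$ be a weight, and suppose that each $K$-finite matrix coefficient $u$ of $\pi$ satisfies
\[
|u(a_H)|\le C(u)\,\e^{(\lambda-\rho)(H)}\psi(H)\qquad\forall H\ge0.
\]
Then, for every $\kappa>0$,
\[
\Phi_\pi(H)\lesssim d(H)^{-\kappa}\,\e^{(\lambda-\rho)(H)}\psi(H)\qquad\forall H\ge0.
\]
If the infinitesimal character of $\pi$ is regular, then this conclusion always holds with $\psi=1$.
\end{theorem}

If no root has multiplicity one, then $d(H)=1$.
The factor $d(H)^{-\kappa}$ may also be omitted when $r=1$, because $\Phi_\pi\le1$.

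\subsection{An induced model}
The representation $\sigma$ is contained in $L^2(M_Q)$, which is induced from the regular representation of $S\cap M_Q$.
We may therefore induce in stages.
We obtain a unitary representation $\tau$ of $S$, on a Hilbert space $\cK$, such that $\Ind_Q^G(\sigma\otimes\e^\Lambda)$ is contained in the representation $\varpi$ of $G$ by left translations on the functions $\xi\colon G\to\cK$ that satisfy
\[
\xi(gs)=\e^{-(\rho+\lambda')\bh(s)}\tau(s)^{-1}\xi(g)\qquad\forall g\in G\quad\forall s\in S.
\]
We identify this space with $L^2(K;\cK)$.
It has a closed invariant subspace $\cV$ on which $\varpi$ is infinitesimally equivalent to $\pi$, and so has the same $K$-finite matrix coefficients.
If $\pi$ is tempered, the equivalence is unitary.
For $\xi,\eta\in L^2(K;\cK)$ and $H\ge0$, define $v_H$ on $K\times K$ by
\begin{equation}\label{eq:v}
v_H(k_1,k_2)\coloneqq\langle\varpi(k_2a_{-H}k_1^{-1})\xi,\eta\rangle
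=\int_K\langle\xi(k_1a_Hx),\eta(k_2x)\rangle_\cK\dd x.
\end{equation}

Throughout, when $H\ge0$ and $\delta,\delta'\in\N^r$ are given, we write
\[
b\coloneqq H-\delta-\delta'.
\]
The next result is more precise than the theorem requires; the extra precision is used in Section 6.

\begin{proposition}\label{prop:main}
For every $\kappa>0$ there is $\eps_0>0$ with the following property.
Let $\psi$ be a positive function on the closed chamber such that
\begin{equation}\label{eq:psi}
C^{-1}\e^{-\eps_0|Y|}\psi(H)\le\psi(H+Y)\le C(Y)\,\psi(H)\qquad\forall H,Y\ge0.
\end{equation}
Suppose that $|u(a_{-H})|\le C(u)\,\e^{(\lambda-\rho)(H)}\psi(H)$ for all $H\ge0$ and all $K$-finite matrix coefficients $u$ of $\pi$, or else that $\psi=1$ and the infinitesimal character is regular.
Then for all $K$-finite unit vectors $\xi,\eta\in\cV$ there are sequences $c$ and $c'$, of norm at most $1$ in $\ell^2(\N^r)$, such that
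\[
\|v_H\|_2^2\lesssim d(H)^{-2\kappa}\,\e^{2(\lambda-\rho)(H)}\sum_{\delta,\delta'\in\N^r}(c_\delta c'_{\delta'})^2\,\e^{-\eps_0|b_-|}\,\psi(b_+)^2\qquad\forall H\ge0.
\]
\end{proposition}

We first deduce the theorem, by the spectral radius argument of \cite{CHH,SW,Cowling}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Psi(H)$ for the asserted bound.
If $u$ is a $K$-finite matrix coefficient of $\pi$, then so is $g\mapsto\overline{u(g^{-1})}$, so the proposition applies to $\psi$.
Since $b_+\le H$, it shows that $\cA\langle\varpi(\cdot)\xi,\eta\rangle(a_{-H})\lesssim\Psi(H)$ for all unit vectors $\xi,\eta\in\cV$.
As $a_{-H}$ is conjugate to $a_{H^*}$ under $K$, the proposition also applies to the weight $H\mapsto\psi(H^*)$, and this gives the same bound at $a_H$.

Take a unit vector $F\in L^2(K\times K)$, and let $f$ be the image of the measure $F\dd k\dd k'$ under $(k,k')\mapsto ka_Hk'$.
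We have shown that $\varpi(f)$ and $\varpi(f^*)$ have norm $O(\Psi(H))$ on $\cV$.
If $\xi\in\mathcal H_\pi$ is $K$-finite, then $\langle\pi(\cdot)\xi,\xi\rangle$ is a matrix coefficient of $\varpi|_\cV$, whence
\[
\limsup_{n\to\infty}\,\langle\pi(f^**f)^n\xi,\xi\rangle^{1/n}\lesssim\Psi(H)^2.
\]
By the spectral theorem and density, $\|\pi(f)\|\lesssim\Psi(H)$.
Taking the supremum over $F$ finishes the proof.
\end{proof}

The proof of Proposition~\ref{prop:main} occupies the next three sections.

\section{The frequency decomposition}

\subsection{An averaging lemma}
We need a version, with parameters, of the smoothing property of averages over analytic manifolds; compare \cite{CNSW,SS}.

Let $\mathcal G$ be a Lie group with Lie algebra $\fr G$, let $P$ be a compact subset of a Euclidean space, and let $\Omega$ be a connected analytic manifold.
Let $\Gamma\colon P\times\Omega\to\mathcal G$ be analytic; functions of $p\in P$ are understood to be analytic in a neighbourhood of $P$.
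We write $\Gamma^{-1}\mathrm d\Gamma$ for the logarithmic derivative in $z\in\Omega$.
Its Taylor coefficients in $z$, at the various points of $\Omega$, are maps from $P$ to $\fr G$.
We say that $W\colon P\to\fr G$ is \emph{generated by} $\Gamma^{-1}\mathrm d\Gamma$ if it is a finite linear combination, with coefficients analytic in $p$, of these maps and their iterated brackets.
Finally, let the functions $\chi(p,\cdot)$ be bounded in $C^1(\Omega)$ and supported in a fixed compact set.

\begin{lemma}\label{lem:average}
Suppose that $W$ is generated by $\Gamma^{-1}\mathrm d\Gamma$.
There are $C$ and $\eps$ such that, for all $p\in P$ and all unitary representations $U$ of a closed subgroup containing $\Gamma(p,\Omega)$, the operator $\mathsf A\coloneqq\int_\Omega\chi(p,z)\,U(\Gamma(p,z))\dd z$ satisfies
\[
\|\mathsf A\,(U(\exp tW(p))-I)\|\le C|t|^\eps\qquad\forall t\in\R.
\]
If $W$ is generated by $\mathrm d\Gamma\,\Gamma^{-1}$, the same holds for $(U(\exp tW(p))-I)\,\mathsf A$.
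\end{lemma}

\begin{proof}
The second statement follows from the first by taking adjoints.
By compactness and a partition of unity, we may work near one point $(p_0,z_0)$, and we may assume that $\Gamma(p,z_0)=1$.

Let $\mathcal O$ be the noetherian ring of analytic germs at $p_0$, and $\mathcal I$ its maximal ideal.
Let $\cL\subseteq\mathcal O\otimes\fr G$ be the Lie algebra over $\mathcal O$ generated by the Taylor coefficients of $\Gamma^{-1}\mathrm d\Gamma$ at $z_0$.
It is a finitely generated module, and is $\mathcal I$-adically closed by Krull's intersection theorem.
Modulo any power of $\mathcal I$, the form $\Gamma^{-1}\mathrm d\Gamma$ is analytic on the connected manifold $\Omega$, with values in a finite-dimensional space.
Hence its Taylor coefficients at every point lie in $\cL$, and $W\in\cL$.

Choose generators $L_1,\dots,L_k$ of $\cL$ whose images $\bar L_j$ form a basis of the real Lie algebra $\bar\cL\coloneqq\cL/\mathcal I\cL$.
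By Krull's theorem for germs at $(p_0,z_0)$, we have $\Gamma^{-1}\mathrm d\Gamma=\sum w_jL_j$, with analytic one-forms $w_j$.
Solving a linear differential equation along the rays from $z_0$, we also write each $\Ad(\Gamma^{\pm1})L_j$ as an analytic combination of $L_1,\dots,L_k$.
Thus, if
\[
\Gamma_n\coloneqq g_1\cdots g_n,\qquad g_j\coloneqq\Gamma(p,z_{2j-1})^{-1}\Gamma(p,z_{2j}),
\]
then $\Gamma_n^{-1}\mathrm d\Gamma_n=\sum w_{j,n}L_j$, with analytic one-forms $w_{j,n}$.

The form $\sum w_j(p_0,\cdot)\bar L_j$ satisfies the Maurer--Cartan equation, so it equals $\bar\Gamma^{-1}\mathrm d\bar\Gamma$ for a map $\bar\Gamma$ into a group with Lie algebra $\bar\cL$.
By construction, $\sum w_{j,n}(p_0,\cdot)\bar L_j=\bar\Gamma_n^{-1}\mathrm d\bar\Gamma_n$.
Choose $n$ and a point at which the range of this form has the largest possible dimension.
Appending further factors shows that this range contains all values of $\Ad(\bar g_1\cdots\bar g_l)\bar\Gamma^{-1}\mathrm d\bar\Gamma$, for arbitrary factors $\bar g_j$.
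By differentiation it contains all iterated brackets, so it is $\bar\cL$.
Hence some $k\times k$ minor $f$ of $(w_{j,n})$ does not vanish identically when $p=p_0$.
By Cramer's rule, there is an analytic vector field $\mathsf V$ such that $\Gamma_n^{-1}\mathsf V\Gamma_n=fW$.

For $p$ near $p_0$, the functions $f(p,\cdot)$ are uniformly of finite type, so the set where $|f|\le\varsigma$ has measure $O(\varsigma^\eps)$ in the domain of integration of $(\mathsf A^*\mathsf A)^n$.
We cut this set out smoothly and integrate by parts along $f^{-1}\mathsf V$ elsewhere, to get
\[
\|(\mathsf A^*\mathsf A)^n(U(\exp tW)-I)\|\lesssim\varsigma^\eps+|t|\varsigma^{-2}\qquad\forall\varsigma\in(0,1].
\]
For $|t|\le1$, take $\varsigma=|t|^{1/3}$, and use the inequality $\|\mathsf AD\|^{2n}\le\|D\|^{2n-1}\|(\mathsf A^*\mathsf A)^nD\|$, which follows from the spectral theorem.
For $|t|>1$ there is nothing to prove.
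\end{proof}

\subsection{Contractions of $\fr k$}
For $q\in[0,1]^r$ and a positive root $\beta=\sum n_i\alpha_i$, set $q^\beta\coloneqq\prod q_i^{n_i}$.
Define linear maps $Z^q$ and $Z_\delta$ on $\fr n$, where $\delta\ge0$, by
\[
Z^q(X)\coloneqq\theta X+q^{2\beta}X,\qquad Z_\delta(X)\coloneqq\e^{-\beta(\delta)}(X+\theta X)\qquad\forall X\in\fr g_\beta.
\]
If $q=\e^{-\delta}$, then $Z_\delta=\Ad(a_\delta)Z^q$.
The space $\fr k^q\coloneqq\fr m+Z^q(\fr n)$ is a subalgebra, equal to $\Ad(a_{-\delta})\fr k$ when $q=\e^{-\delta}$.
Moreover, $\fr g=\fr k^q\oplus\fr s$, and the corresponding projections $\mathrm p_{\fr k}$ and $\mathrm p_{\fr s}$ are polynomial in $q$.

Set $\fr n_i\coloneqq\fr g_{\alpha_i}\oplus\fr g_{2\alpha_i}$, and let $\mathcal N$ be the Lie algebra over $\R[q]$ generated by all the $Z^q(\fr n_i)$.
If $X\in\fr g_{\alpha_i}$ and $X'\in\fr g_\beta$, where $\beta\ne\alpha_i$ is positive, then
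\[
[Z^q(X),Z^q(X')]=Z^q([X,X'])+q_i^2Z^q([\theta X,X']).
\]
By induction on the height, $\mathcal N$ contains $Z^q(X)$ for all $X\in\fr n$.

As a module, $\mathcal N$ has finitely many generators $N_j^q$.
We take these to be the $Z^q(X)$, where $X$ runs over bases of root vectors of the $\fr n_i$, together with some of their iterated brackets.
Then there are sums $\beta_j$ of positive roots such that
\begin{equation}\label{eq:homog}
\Ad(a_Y)N_j^{q\e^{-Y}}=\e^{-\beta_j(Y)}N_j^q\qquad\forall Y\ge0.
\end{equation}
Set $N_{j,\delta}\coloneqq\Ad(a_\delta)N_j^{\e^{-\delta}}=\e^{-\beta_j(\delta)}N_{j,0}\in\fr k$.
The brackets of the $N_{j,\delta}$ are combinations of the $N_{j,\delta}$ with coefficients bounded independently of $\delta$.
On their span, define
\[
\|W\|_\delta\coloneqq\min\Bigl\{\sum|t_j|:W=\sum t_jN_{j,\delta}\Bigr\}.
\]
Let $\cB_\delta$ be the set of products of at most $L$ elements of $M\cup\{\exp W:\|W\|_\delta\le L\}$.
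The constant $L$ depends only on $G$, and will be enlarged finitely many times without comment.
If $0\le\gamma\le\delta$ and $k\in\cB_\delta$, then $a_{\mp\delta}ka_{\pm\delta}$ lies in a fixed compact subset of $G$, and
\begin{equation}\label{eq:norms}
\|W\|_\gamma\le\|W\|_\delta\le\e^{C|\delta-\gamma|}\|W\|_\gamma,\qquad\|\Ad(k)W\|_\delta\lesssim\|W\|_\delta.
\end{equation}
Also, $\|Z_\delta(X)\|_\gamma\lesssim\e^{\gamma_i-\delta_i}|X|$ for $X\in\fr n_i$.

\subsection{The Littlewood--Paley operators}
Let $R$ be the representation of $K$ by right translations on $L^2$ functions with values in a Hilbert space.
From now on, $\chi$ denotes a smooth, compactly supported, radial probability density on the Euclidean space at hand.
Set $S^i_{-1}\coloneqq0$, and define
\[
S^i_n\coloneqq\int_{\fr n_i}\chi(X)\,R(\exp Z_{n\omega_i}(X))\dd X,\qquad
T_\delta\coloneqq\prod_{i=1}^r\bigl(S^i_{\delta_i}-S^i_{\delta_i-1}\bigr),
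\]
for $n\in\N$ and $\delta\in\N^r$.
The factors are self-adjoint, and may be taken in any fixed order.
The sums of the $T_\delta$ over increasing cubes converge strongly to $I$.

\begin{lemma}\label{lem:LP}
For all $\delta,\gamma\in\N^r$, all $s,n\in\N$ and all $k\in\cB_{(\delta-s)_+}$,
\begin{enumerate}
\item[(i)] $\|T_\delta R(k)(R(\exp W)-I)\|\lesssim\e^{Cs}\|W\|_\delta^\eps$;
\item[(ii)] $\|T_\delta R(k)S^i_n\|\lesssim\e^{Cs-\eps(\delta_i-n)}$;
\item[(iii)] $\|T_\delta R(k)T_\gamma^*\|\lesssim\e^{Cs-\eps|\delta-\gamma|}$.
\end{enumerate}
Moreover, $\|f\|^2\asymp\sum\|T_\delta f\|^2$, and every $f$ may be written as $\sum T_\gamma^*f_\gamma$, where $\sum\|f_\gamma\|^2\lesssim\|f\|^2$.
\end{lemma}

\begin{proof}
Let $S_\vt$ be the product of the $S^i_{\vt_i}$ in any order.
We conjugate by $a_{-\vt}$ and apply Lemma~\ref{lem:average}, with $q$ and the coefficients of $W$ as parameters, to obtain
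\begin{equation}\label{eq:regular}
\|S_\vt(R(\exp W)-I)\|+\|(R(\exp W)-I)S_\vt\|\lesssim\|W\|_\vt^\eps.
\end{equation}
Since $T_\delta$ is a signed sum of at most $2^r$ operators $S_\vt$, with $|\vt-\delta|\le r$, (i) follows from this and \eqref{eq:norms}.

In (ii), we may assume that $n<\delta_i$.
Take $m\in\N$, and define $\vt$ by $\vt_i\coloneqq n$ and $\vt_l\coloneqq\delta_l+m$ when $l\ne i$.
By (i), replacing $S_n^i$ by $S_\vt$, with $S^i_n$ as its last factor, introduces an error $O(\e^{Cs-\eps m})$.
The $i$th factor of $T_\delta$ equals $(S^i_{\delta_i}-I)-(S^i_{\delta_i-1}-I)$.
Therefore $T_\delta R(k)$ is an integral, against a measure of bounded variation, of operators $R(k')(R(\exp W)-I)$, where $W=\Ad(k'')Z_\delta(X)$, the vector $X\in\fr n_i$ is bounded, and $k''\in\cB_{(\delta-s)_+}$.
Passing through the norm indexed by $\min(\vt,(\delta-s)_+)$, we see from \eqref{eq:norms} that $\|W\|_\vt\lesssim\e^{C(s+m)-(\delta_i-n)}$.
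Now use \eqref{eq:regular}, and let $m$ be the integer part of a small multiple of $\delta_i-n$.

For (iii), choose $i$ to maximise $|\delta_i-\gamma_i|$, and set $n\coloneqq\lfloor(\delta_i+\gamma_i)/2\rfloor$.
Insert $S^i_n+(I-S^i_n)$ after $R(k)$.
The first term is controlled by (ii), applied to the operator with the larger index, and the second by (i), applied to the other.

By (iii) and Schur's test, $\sum\|T_\delta f\|^2\lesssim\|f\|^2$.
For the converse we argue as in \cite{Street,SS}.
Estimate (iii) also holds with the order of the factors reversed, so $\|T_\delta^*T_\gamma\|\lesssim\e^{-\eps|\delta-\gamma|}$.
By the Cotlar--Stein lemma, the terms with $|\delta-\gamma|>m$ in the identity $I=\sum T_\delta^*T_\gamma$ contribute at most $\frac12$ in norm when $m$ is large.
Hence $\|f\|^2\lesssim\sum\|T_\delta f\|^2$.
Finally, take $f_\gamma\coloneqq T_\gamma(\sum T_\delta^*T_\delta)^{-1}f$.
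\end{proof}

\section{The induced representations}
Say that an operator $T$ is \emph{adapted to} $\delta$ if $T=T_\delta\int R(k)\dd m(k)$, where $m$ is a real measure on $\cB_\delta$ of total variation at most $1$.
This section is devoted to the following estimate, in which only the unitarity of $\tau$ and \eqref{eq:Kostant} are used.

\begin{proposition}\label{prop:apriori}
Let $\kappa>0$.
For all unit vectors $\xi,\eta\in L^2(K;\cK)$ there are sequences $c$ and $c'$ of norm at most $1$ in $\ell^2(\N^r)$, depending only on $\xi$ and on $\eta$ respectively, such that
\[
\|(T\otimes T')v_H\|_2\lesssim d(H)^{-\kappa}\,\e^{(\lambda-\rho)(H)}(1+|b|)^C\e^{-\eps|b_-|}\,(\|T\|\,\|T'\|)^{1/2}\,c_\delta c'_{\delta'}
\]
whenever $H\ge0$ and $T$ and $T'$ are adapted to $\delta$ and $\delta'$.
\end{proposition}

\subsection{Coordinates on $K$}
Let $K_i$ be the centraliser of $\ker\alpha_i$ in $K$, and let $w_i\in K_i$ represent the simple reflection.
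Each $k\in K_i\setminus M$ has the form $w_i\bk(\bar n)m$, where $\bar n\in\exp\theta\fr n_i$ and $m\in M$; set $|k|\coloneqq\e^{-\alpha_i\bh(\bar n)/2}$.
By the rank one formula for $\bh(\bar n)$ \cite[Theorem~IX.3.8]{Helgason}, $|k|\le1$, and $|k|^{-1}$ is comparable to $1$ plus a homogeneous norm of $\bar n$.
Let $\nu_i$ be the image of $\e^{-\rho\bh(\bar n)}\dd\bar n\dd m$ in $K_i$.
It is a multiple of $|k|^{-D}\dd k$, where $D$ is the homogeneous dimension of $\fr n_i$.
Each shell $\{\e^{-n-1}<|k|\le\e^{-n}\}$ has $\nu_i$-measure comparable to $1$.

This shell is covered by the elements $\exp(Z_{n\omega_i}(X))m$, where $X\in\fr n_i$, $|X|\le L$ and $m\in M$.
For bounded $n$, this holds because $K_i/M$ is a compact connected normal homogeneous space.
For large $n$, we have $kMS=\bar n'MS$, where $\bar n'\in\exp\theta\fr n_i$ has homogeneous norm $O(\e^{-n})$.
It then suffices to conjugate by $a_{-n\omega_i}$ and to note that $X\mapsto\exp(Z^q(X))MS$ tends to the chart $X\mapsto\exp(\theta X)MS$ as $q_i\to0$.
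The covering map has Jacobian $O(\e^{-Dn})$, so on the shell, $\nu_i$ is dominated by a fixed multiple of the image of $\mathrm dX\dd m$.

Fix a reduced expression $w_{i_1}\cdots w_{i_\ell}$ for $w_0$.
By the Bruhat decomposition, almost every $y\in K$ is a product $k_1\cdots k_\ell$, where $k_j\in K_{i_j}\setminus M$, and the factors are unique up to elements of $M$.
Thus the $|k_j|$ are semialgebraic functions of $yM$.
We use the Gindikin--Karpelevich--Schiffmann factorisation of intertwining integrals \cite{Schiffmann} in the following form, which holds for all $t\ge0$ by positivity.
The image of $\e^{-(1+t)\rho\bh(\bar n)}\dd\bar n\dd m$ under the map $(\bar n,m)\mapsto w_0\bk(\bar n)m$ on $\bar N\times M$ is a multiple of the convolution of the measures $|k|^{te_j}\dd\nu_{i_j}(k)$, where the $e_j$ are positive constants.
When $t=1$ this is Haar measure; when $t=0$ we call it $\nu$.

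For $\bn\in\N^\ell$, let $K_\bn$ be the set where $\e^{-n_j-1}<|k_j|\le\e^{-n_j}$ for all $j$.
On $K_\bn$, the measure $\nu$ is dominated by a fixed multiple of the law of
\begin{equation}\label{eq:box}
y=\exp Z_{n_1\omega_{i_1}}(X_1)\cdots\exp Z_{n_\ell\omega_{i_\ell}}(X_\ell)\,m,
\end{equation}
where $m$ is uniformly distributed in $M$ and the $X_j$ are independent, with fixed smooth radial densities of compact support.
For $y\in K_\bn$, define $n(y)\in\N^r$ by $n(y)_i\coloneqq\min\{n_j:i_j=i\}$; then $y\in\cB_{n(y)}$.

On $\cB_\vt$ we have $\bh(a_{-\vt}y)=-\vt+O(1)$.
Since $\e^{-2\rho\bh(a_{-\vt}y)}$ has integral $1$, the Haar measure of $\cB_\vt$ is $O(\e^{-2\rho(\vt)})$.
Now $|K_\bn|\asymp\e^{-\sum e_jn_j}$, and the set $K_\bn$ with $n_j=\vt_{i_j}$ lies in $\cB_\vt$.
It follows that
\begin{equation}\label{eq:boxvolume}
|K_\bn|\lesssim\e^{-2\rho(\vt)}\exp\Bigl(-\sum_je_j(n_j-\vt_{i_j})\Bigr)\qquad\forall\bn\in\N^\ell\quad\forall\vt\in\N^r.
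\end{equation}

\subsection{A partition of the integral}
Fix $H$, $\delta$ and $\delta'$.
Write $a\coloneqq a_H$, $y\coloneqq\bk(ax)$, and
\[
\mathrm d\mu\coloneqq\e^{-\rho\bh(ax)}\dd x=\e^{\rho\bh(ax)}\dd y=\e^{-\rho\bh(a^{-1}y)}\dd y.
\]
If $y=w_0\bk(\bar n)m$, then $\bh(a^{-1}y)=\bh(a_{H^*}\bar na_{-H^*})+H^*-\bh(\bar n)$.
So, as measures in $y$,
\begin{equation}\label{eq:munu}
\mu\lesssim\e^{-\rho(H)}\nu.
\end{equation}

Formula \eqref{eq:v} is symmetric in $\xi$ and $\eta$.
Indeed, extend $\eta$ to $G$ using $-\lambda'$ in place of $\lambda'$, take $w_0^{-1}y$ as the variable of integration, and replace each $k_j$ by $k_jw_0$.
This interchanges $\xi$ and $\eta$, and replaces $(H,x,y)$ by $(H^*,w_0^{-1}y,w_0^{-1}x)$.
Conjugation by $w_0$ turns $\cB_\delta$ and $T_\delta$ into objects of the same kind with index $\delta^*$.

For almost every $x$, let $s$ be the least element of $\N$ such that
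\[
n(y)\ge\delta-s\qquad\text{and}\qquad n(w_0^{-1}x)^*\ge\delta'-s.
\]
If $s\ge1$, one of these $2r$ scalar inequalities is an equality.
We partition $K$ into sets $E$ according to the value of $s$ and, when $s\ge1$, the first equality that occurs.
Given such a set $E$, write
\[
\vt\coloneqq(\delta-s)_+,\qquad\vt'\coloneqq(\delta'-s)_+,\qquad\tilde b\coloneqq H-\vt-\vt',
\]
so that $|\tilde b-b|\le2rs$.
On $E$ we have $y\in\cB_\vt$ and $xw_0^{-1}\in\cB_{\vt'}$, and hence
\begin{equation}\label{eq:position}
\rho\bh(a_{-\vt}ax)=\rho\bh(ax)-\rho(\vt)+O(1),\qquad\rho\bh(a_{\vt'}x)=-\rho(\vt')+O(1).
\end{equation}
Set $x_1\coloneqq\bk(a_{\vt'}x)$.
Wherever \eqref{eq:position} holds, $\mathrm dx\asymp\e^{-2\rho(\vt')}\dd x_1$, and the identity $a_{-\vt}a=a_{\tilde b}a_{\vt'}$ gives
\begin{equation}\label{eq:density}
\rho\bh(ax)=\rho\bh(a_{\tilde b}x_1)+\rho(\vt)-\rho(\vt')+O(1).
\end{equation}
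By \eqref{eq:HC}, the set $E$, or any other set on which \eqref{eq:position} holds, satisfies
\begin{equation}\label{eq:measure}
\mu(E)\lesssim\e^{-\rho(H)}(1+|\tilde b|)^C\,\e^{-|\tilde b_-|}.
\end{equation}

Let $v^E$ be the part of the integral \eqref{eq:v} taken over $E$.
We regard functions on $K\times K$ as kernels of operators on $L^2(K)$.
The next lemma captures the cancellation in $v^E$.

\begin{lemma}\label{lem:gain}
Let $\xi$ and $\eta$ be unit vectors, and let $T$ and $T'$ be adapted to $\delta$ and $\delta'$.
If $s\ge1$, then
\[
\|(T\otimes T')v^E\|_{\mathrm{op}}\lesssim d(H)^{-C}\,\e^{(\lambda-\rho)(H)}(1+s+|b|)^C\,\e^{C|\tilde b_-|-\eps s}.
\]
\end{lemma}

Granting the lemma for the moment, we prove the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
The value of $(T\otimes T')v^E$ at $(k_1,k_2)$ is
\[
\int_E\bigl\langle\tau(\bs(ax))^{-1}(TR(y)\xi)(k_1),(T'R(x)\eta)(k_2)\bigr\rangle_\cK\,\e^{-\lambda'\bh(ax)}\dd\mu.
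\]
For each $x$, the inner product is the kernel of a product of two Hilbert--Schmidt operators.
By \eqref{eq:Kostant}, the trace norm of $(T\otimes T')v^E$ is therefore at most
\begin{equation}\label{eq:trace}
\e^{\lambda(H)}\int_E\|TR(y)\xi\|\,\|T'R(x)\eta\|\dd\mu.
\end{equation}

Write $\xi=\sum T_\gamma^*\xi_\gamma$ and $R(w_0)\eta=\sum T_{\gamma'}^*\eta_{\gamma'}$, as in Lemma~\ref{lem:LP}.
The contribution of the pair $(\gamma,\gamma')$ to $(T\otimes T')v^E$ has $L^2$ norm bounded by a multiple of
\[
\e^{(\lambda-\rho)(H)}(1+s+|b|)^C\,\|\xi_\gamma\|\,\|\eta_{\gamma'}\|
\]
times any one of the three quantities
\[
\|T\|\,\|T'\|\,\e^{-|\tilde b_-|},\qquad
\e^{Cs-\eps|\delta-\gamma|-\eps|\delta'-\gamma'|},\qquad
d(H)^{-C}\e^{C|\tilde b_-|-\eps s}.
\]
The first two come from \eqref{eq:measure}, \eqref{eq:trace} and Lemma~\ref{lem:LP}(iii).
The third follows from the first if $s=0$.
If $s\ge1$, it follows from Lemma~\ref{lem:gain}, as the square of the Hilbert--Schmidt norm is at most the product of the trace norm and the operator norm.

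Take the geometric mean with weights $1-t_2-t_3$, $t_2$ and $t_3$, where $t_3$ is small in terms of $\kappa$, and $t_2$ is small in terms of $t_3$.
Since $|b_-|\le|\tilde b_-|+2rs$, this mean is at most a multiple of
\[
d(H)^{-\kappa}(\|T\|\,\|T'\|)^{1/2}\,\e^{-\eps(s+|b_-|+|\delta-\gamma|+|\delta'-\gamma'|)}.
\]
Summing over $E$, $\gamma$ and $\gamma'$ gives the result, where $c_\delta$ is a fixed multiple of $\sum_\gamma\e^{-\eps|\delta-\gamma|}\|\xi_\gamma\|$, and $c'_{\delta'}$ is defined likewise.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
By symmetry, we may assume that $n(y)_i=\delta_i-s=\vt_i$ on $E$.
Let $F_1$ and $F_2$ be unit vectors in $L^2(K)$, and set $F\coloneqq T^*F_1$ and $F'\coloneqq T'^*F_2$.
We must estimate
\[
\int_E\langle\xi_F(ax),\eta_{F'}(x)\rangle_\cK\dd x,
\qquad\text{where}\quad\xi_F(g)\coloneqq\int_K\xi(kg)\overline{F(k)}\dd k,
\]
and $\eta_{F'}$ is defined in the same way.
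The trivial bound for this integral is $\e^{\lambda(H)}\mu(E)\|F\|\,\|F'\|$.

Let $n\coloneqq\vt_i+\lfloor s/2\rfloor$.
By Lemma~\ref{lem:LP}(ii), $\|S^i_nF\|\lesssim\e^{-\eps s}$, so the trivial bound suffices for $S^i_nF$.
The remainder $(I-S^i_n)F$ is an average of functions of the form
\begin{equation}\label{eq:F}
(I-R(\exp Z_\vt(X_0)))F_0,\qquad X_0\in\fr n_i,\quad|X_0|\lesssim\e^{-s/2},\quad\|F_0\|\lesssim1.
\end{equation}
From now on, we assume that $F$ itself has this form.

\emph{Step 1: a flow.}
At most one of $\alpha_i$ and $2\alpha_i$ is a root of multiplicity one.
If there is one, call it $\beta$, and choose $X_\beta\in\fr g_\beta$ such that $H_\beta\coloneqq[\theta X_\beta,X_\beta]$ satisfies $\beta(H_\beta)=2$.
Set
\[
k_t\coloneqq\exp\bigl(t\,\e^{-|\beta(\tilde b)|}Z_{\vt'}(X_\beta)\bigr).
\]
With $q\coloneqq\e^{-\vt}$, we have $a_{-\vt}ak_ta^{-1}a_\vt=\exp tW'$, where
\[
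W'=h_1X_\beta+h_2Z^q(X_\beta),\qquad
h_1=\e^{\beta(\tilde b)-|\beta(\tilde b)|}(1-\e^{-2\beta(H)}),\qquad h_2\in[0,1].
\]
Note that $h_1\gtrsim d(H)\,\e^{-4|\tilde b_-|}$.
If there is no such root, set $k_t\coloneqq1$, $W'\coloneqq0$ and $h_1\coloneqq1$.

Let $\tilde y\coloneqq a_{-\vt}ya_\vt$, which is bounded when $y\in\cB_\vt$.
Then $\exp(tW')\tilde y=y_t\sigma_t$, where $y_0=\tilde y$, $\sigma_0=1$ and
\begin{equation}\label{eq:ODE}
y_t^{-1}\dot y_t=\mathrm p_{\fr k}\Ad(y_t^{-1})W',\qquad\dot\sigma_t\sigma_t^{-1}=\mathrm p_{\fr s}\Ad(y_t^{-1})W'.
\end{equation}
The Iwasawa components of $ak_ta^{-1}y$ are the conjugates of $y_t$ and $\sigma_t$ by $a_\vt$.
There is a constant $t_0>0$ such that, for $|t|\le t_0$, the solution of \eqref{eq:ODE} is bounded and analytic in all the data, including at the boundary of $[0,1]^r$.
In particular, $\bh(ak_tx)=\bh(ax)+O(1)$ for $x\in E$ and $|t|\le t_0$.
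Hence \eqref{eq:position} and \eqref{eq:measure} hold for $\tilde E\coloneqq\bigcup_{|t|\le t_0}k_tE$.

The sets $E/M$ belong to a fixed semialgebraic family, and the orbits of the flow in $K/M$ are algebraic curves.
So $E$ meets each orbit in a bounded number of arcs.
Let $\varsigma\coloneqq\e^{-s/8}$.
The points within time $\varsigma t_0$ of an end of one of these arcs have $\mu$-measure $O(\varsigma\mu(\tilde E))$.
With an acceptable error, we may therefore replace our integral by
\[
\int_E\int_\R\chi(t)\,\langle\xi_F(ak_{\varsigma t}x),\eta_{F'}(k_{\varsigma t}x)\rangle_\cK\dd t\dd x,
\]
where $\chi$ is supported in $(-t_0,t_0)$.

Let $\Pi_\omega$ be the spectral projections of the periodic group $R(k_{\varsigma t})$, indexed by real frequencies $\omega$.
The part of $\eta_{F'}(k_{\varsigma t}x)$ that comes from $\Pi_\omega F'$ is $\e^{i\omega t}$ times a vector of norm at most $\|\Pi_\omega F'\|\,\|\Pi_\omega R(x)\eta\|$.
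By the Cauchy--Schwarz inequality, the last integral is at most
\begin{equation}\label{eq:reduced}
\e^{\lambda(H)}\int_E\Bigl(\sum_\omega\|\Pi_\omega F'\|^2J_\omega(y)^2\Bigr)^{1/2}\dd\mu
\end{equation}
in absolute value, where
\[
J_\omega(y)\coloneqq\Bigl\|\int_\R\chi(t)\,\e^{-i\omega t}\,\xi_F(ak_{\varsigma t}a^{-1}y)\dd t\Bigr\|_\cK\lesssim1.
\]

\emph{Step 2: reduction to one box.}
Consider the sets $K_\bn$ that $y$ visits when $x\in E$.
For these, $n_j\ge\vt_{i_j}$ for all $j$, with equality for some index $j_0$ such that $i_{j_0}=i$.
We claim that
\begin{equation}\label{eq:claim}
\int_{K_\bn}J_\omega^2\dd\nu\lesssim\bigl(\e^{-s/2}(\varsigma h_1)^{-2}\bigr)^\eps=\bigl(\e^{-s/4}h_1^{-2}\bigr)^\eps,
\end{equation}
uniformly in $\bn$ and $\omega$.
By \eqref{eq:density}, $\mathrm d\mu\lesssim\e^{2\rho(\vt)-\rho(H)+C|\tilde b|}\dd y$ on $E$.
By \eqref{eq:boxvolume}, the sets $K_\bn$ for which some $n_j-\vt_{i_j}$ exceeds a large multiple of $1+s+|b|$ thus account for $\mu$-measure $O(\e^{-\rho(H)-s})$.
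There are $O((1+s+|b|)^\ell)$ others, and on each of these we use \eqref{eq:munu}, the Cauchy--Schwarz inequality and \eqref{eq:claim}.
This bounds \eqref{eq:reduced} as required, so it remains to prove the claim.

\emph{Step 3: proof of the claim.}
We parametrise $y$ as in \eqref{eq:box}, with $m$ in one component of $M$, and consider the map
\[
\Gamma\coloneqq\bigl(y_{\varsigma t},\ y_{\varsigma t'}^{-1},\ \sigma_{\varsigma t'}\sigma_{\varsigma t}^{-1},\ t-t'\bigr)\in G\times G\times S\times\R
\]
of the variables $(X_1,\dots,X_\ell,m,t,t')$.
It is analytic in these and in the parameters $q_l$, $\varsigma h_1$, $\varsigma h_2$ and $\e^{\vt_{i_j}-n_j}$ (where $j\ne j_0$), all of which lie in $[0,1]$.
Let $U$ be the unitary representation on $L^2(K\times K;\cK)$ obtained by conjugating the first three components by $a_\vt$, and then applying the tensor product of $R$, $R$, $\tau$ and the character $t\mapsto\e^{-i\omega t}$.
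Expanding the square, we find that the mean of $J_\omega^2$ equals $\langle\mathsf Af_1,f_2\rangle$, where
\[
f_1(k_1,k_2)\coloneqq F(k_2)\,\xi(k_1),\qquad f_2(k_1,k_2)\coloneqq F(k_1)\,\xi(k_2),
\]
and $\mathsf A$ is an average of $U(\Gamma)$ as in Lemma~\ref{lem:average}; the factors $\e^{-(\rho+\lambda')\bh(\sigma)}$ are included in the amplitude.
Write $h\coloneqq\varsigma h_1$.
In view of \eqref{eq:F} and Lemma~\ref{lem:average}, it is enough to show that
\begin{equation}\label{eq:generated}
h^2\,(Z^q(X),0,0,0)\ \text{ is generated by }\ \mathrm d\Gamma\,\Gamma^{-1}\qquad\forall X\in\fr n_i.
\end{equation}
We compute at points where $t=t'=0$ and $X_j=0$ for $j\ne j_0$.
There, $\tilde y=\exp(Z^q(X_{j_0}))m$.

Differentiating in the direction $X$ at $X_{j_0}=0$ produces
\[
\bigl(Z^q(X),\,-\Ad(m^{-1})Z^q(X),\,0,\,0\bigr).
\]
The derivative of this in $m$, along $Y\in\fr m$, is $(0,\Ad(m^{-1})Z^q([Y,X]),0,0)$.
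Adding the first expression, with $[Y,X]$ in place of $X$, we obtain $(Z^q([Y,X]),0,0,0)$.
If $X\ne0$ is a root vector, then $[\fr m,X]$ is the orthogonal complement of $X$ in its root space, by $\fr{sl}_2$ theory.
This proves \eqref{eq:generated} for the root spaces of dimension at least two.

Finally, let $X=X_\beta$ and $Z\coloneqq Z^q(X)$.
Then
\[
[Z,X]=H_\beta,\qquad[Z,H_\beta]=2Z-4q^{2\beta}X,\qquad\Ad(m)X=\pm X.
\]
By \eqref{eq:ODE}, differentiating in $t$ at $X_{j_0}=uX$ produces
\[
\bigl(\mathrm p_{\fr k}\,\e^{-u\ad Z}\varsigma W',\ 0,\ -\Ad(m^{-1})\,\mathrm p_{\fr s}\,\e^{-u\ad Z}\varsigma W',\ 1\bigr).
\]
The first two derivatives of this at $u=0$ are
\[
V_1\coloneqq(0,0,hH_\beta,0)\qquad\text{and}\qquad V_2\coloneqq(2hZ,0,\pm4hq^{2\beta}X,0).
\]
Now $2hV_2-[V_1,V_2]=4h^2(Z,0,0,0)$, and \eqref{eq:generated} follows.
\end{proof}

\section{From $K$-finite to uniform estimates}
We now use the infinitesimal character of $\pi$.
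In this section $\varpi$ acts on $\cV$, and $\varpi^\dagger(g)\coloneqq\varpi(g^{-1})^*$; the two representations agree on $K$.
We write $\|\cdot\|_l$ for the Sobolev norm of order $l$, defined by the action of $U(\fr g)$ in whichever of them is in use, and $\|\cdot\|_{-l}$ for the dual of the corresponding norm for the other.
By \eqref{eq:HC}, \eqref{eq:Kostant}, \eqref{eq:v} and the Sobolev inequality on $K$,
\begin{equation}\label{eq:smooth}
|\langle\varpi(a_{-Y})\zeta,\zeta'\rangle|\lesssim\e^{(\lambda-\rho)(Y)}(1+|Y|)^C\,\|\zeta\|_{\dim K}\|\zeta'\|_{\dim K}\qquad\forall Y\ge0.
\end{equation}

\subsection{Difference equations}
We first show that smoothness in the directions $N^q_j$ is enough for an estimate like \eqref{eq:smooth}.

\begin{lemma}\label{lem:pairing}
For every $l\in\N$ there is $n\in\N$ such that, for all $q,q'\in[0,1]^r$, all $Y\ge0$ and all smooth vectors $\zeta$ and $\zeta'$,
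\[
|\langle\varpi(a_{-Y})\zeta,\zeta'\rangle|\lesssim\e^{(\lambda-\rho)(Y)}(1+|Y|)^C\sum_{D,D'}\|\varpi(D)\zeta\|_{-l}\,\|\varpi^\dagger(D')\zeta'\|_{-l}.
\]
Here $D$ and $D'$ run over the monomials of degree at most $n$ in the $N_j^q$ and in the $\theta N_j^{q'}$ respectively.
\end{lemma}

\begin{proof}
We begin by checking that an element $X$ of $\fr g$ that is Killing-orthogonal to all $N^q_j$ and $\theta N_j^{q'}$ is semisimple.
It is orthogonal to $Z^q(\fr n)$ and $\theta Z^{q'}(\fr n)$, so its root components satisfy
\[
\theta X_\beta=-q^{2\beta}X_{-\beta}\qquad\text{and}\qquad X_{-\beta}=-q'^{\,2\beta}\,\theta X_\beta
\]
for all positive $\beta$.
Hence $X_\beta+X_{-\beta}$ lies in $\fr p$, and vanishes unless $q^\beta=1$.
Thus $X=X_{\fr m}+X_{\fr p}$, where $X_{\fr m}\in\fr m$ and $X_{\fr p}\in\fr p$.
If $q^\beta=1$, then $Z^q(\fr g_\beta)\subseteq\fr k$, so $X_{\fr m}$, like $X$, is orthogonal to $[Z^q(\fr g_\beta),Z^q(\fr g_\beta)]$.
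This forces $X_{\fr m}$ to centralise $\fr g_{\pm\beta}$.
So $X_{\fr m}$ and $X_{\fr p}$ commute, and $X$ is semisimple.

Choose generators $z_i$ of the kernel of the infinitesimal character whose symbols are the basic invariant polynomials.
The common zeros of these symbols are the nilpotent elements.
View $N_j^q$ as a left invariant vector field and $\theta N_j^{q'}$ as a right invariant one.
If $k$ is a multiple of all the $\deg z_i$, then by the previous paragraph, the operator
\[
\sum_i(z_i^*z_i)^{k/\deg z_i}+(-1)^k\sum_j\bigl((N_j^q)^{2k}+(\theta N_j^{q'})^{2k}\bigr)
\]
is elliptic at the identity.
By compactness, it is elliptic on a fixed neighbourhood $\mathcal U$ of the identity, uniformly in $q$ and $q'$.
Given $m\in\N$, take $2k>m+\dim G$.
The interior elliptic estimate shows that every smooth matrix coefficient $f$ satisfies
\[
|f(1)|\lesssim\|f\|_{H^{-m}(\mathcal U)}+\sum_j\bigl(\|(N_j^q)^{2k}f\|_{H^{-m}(\mathcal U)}+\|(\theta N_j^{q'})^{2k}f\|_{H^{-m}(\mathcal U)}\bigr).
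\]

Apply this, with parameters $(q,q'\e^{-Y})$, to $f(g)\coloneqq\langle\varpi(a_{-Y}g)\zeta,\zeta'\rangle$.
By \eqref{eq:homog}, we are reduced to estimating expressions $\langle\varpi(a_{-Y})\zeta_1,\varpi^\dagger(D')\zeta'\rangle$, where $\zeta_1=\varpi(\phi)\varpi(D)\zeta$ and $\phi\in C_c^\infty(\mathcal U)$ has $H^m$ norm at most $1$.
Note that $\|\zeta_1\|_{m-l}\lesssim\|\varpi(D)\zeta\|_{-l}$.

Now apply the inequality again, with parameters $(\e^{-Y},q')$ and with $l+\dim K$ in place of $m$, to $g\mapsto\langle\varpi(ga_{-Y})\zeta_1,\varpi^\dagger(D')\zeta'\rangle$.
This smooths the second vector to order $\dim K$.
By \eqref{eq:homog}, the cost is a number of derivatives of $\zeta_1$ along $\fr k$, and this number does not depend on $m$.
If $m$ was chosen large enough, \eqref{eq:smooth} gives the result.
\end{proof}

Fix $K$-finite unit vectors $\xi,\eta\in\cV$, and let $c$ and $c'$ be as in Proposition~\ref{prop:apriori}.
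Given $\delta$ and $\delta'$, set
\[
V(H)\coloneqq\e^{(\rho-\lambda)(H)}(T_\delta\otimes T_{\delta'})v_H\in L^2(K\times K),
\]
and let $\mathsf E_i$ denote translation by $\omega_i$.

\begin{lemma}\label{lem:difference}
There are monic polynomials $p_1,\dots,p_r$, depending only on $\pi$, such that
\[
\|p_i(\mathsf E_i)V(H)\|_2\lesssim d(H)^{-\kappa}(1+|b|)^C\,\e^{C|b_-|-\eps b_i}\,c_\delta c'_{\delta'}
\]
whenever $H\ge0$ and $b_i\ge0$.
If the infinitesimal character is regular, the $p_i$ have simple roots.
\end{lemma}

\begin{proof}
For $T$ adapted to $\delta$, let $\zeta_T$ be the result of applying $T$ to the $\cV$-valued function $k\mapsto\varpi(k^{-1})\xi$.
Define $\zeta'_{T'}$ similarly, using $\eta$.
We first show that, for large $l$,
\begin{equation}\label{eq:Bessel}
\Bigl(\int_K\|\varpi(a_{-\delta})\zeta_T(k)\|_{-l}^2\dd k\Bigr)^{1/2}\lesssim\e^{(\lambda-\rho)(\delta)}c_\delta.
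\end{equation}
Apply Proposition~\ref{prop:apriori} at the point $\delta+1$, where $d=1$, and sum over $\delta'$.
This gives $\|(T\otimes I)v_{\delta+1}\|_2\lesssim\e^{(\lambda-\rho)(\delta)}c_\delta$, with any unit vector in place of $\eta$.
Let this vector run over an orthonormal basis of a $K$-isotypic subspace of $\cV$.
We find that the component of $\varpi(a_{-\delta-1})\zeta_T$ in that subspace obeys the same $L^2$ bound, multiplied by the square root of the dimension.
These dimensions grow polynomially, so we may sum against a large negative power of the Casimir eigenvalue of $K$, and \eqref{eq:Bessel} follows.
The same argument applies to $\varpi^\dagger(a_{\delta'})\zeta'_{T'}$.

Next we smooth $T_\delta$.
For $t$ less than a small constant $t_1$, set
\[
T\coloneqq T_\delta\prod_j\int_\R\chi(u)\,R(\exp tuN_{j,\delta})\dd u,
\]
and define $T'$ similarly.
Then $\|T-T_\delta\|\lesssim t^\eps$, by Lemma~\ref{lem:LP}(i).
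By Proposition~\ref{prop:apriori}, replacing $T_\delta\otimes T_{\delta'}$ by $T\otimes T'$ changes $p_i(\mathsf E_i)V(H)$ by
\begin{equation}\label{eq:error}
O\bigl(t^\eps d(H)^{-\kappa}(1+|b|)^Cc_\delta c'_{\delta'}\bigr).
\end{equation}
The logarithmic derivatives of $\prod_j\exp u_jN_{j,\delta}$ are obtained from the $N_{j,\delta}$ by a matrix $I+O(|u|)$, which is smooth in $u$, uniformly in $\delta$.
Inverting this matrix and integrating by parts, we see that $T\,\mathrm dR(D)$ is $O(t^{-n})$ times an operator adapted to $\delta$ when $D$ is a monomial of degree $n$ in the $N_{j,\delta}$.
Note also that $\varpi(W)\zeta_T=-\zeta_{T\mathrm dR(W)}$ for $W\in\fr k$.

Since $H\ge0$, there are $\vt$ and $\vt'$ such that $0\le\vt\le\delta$, $0\le\vt'\le\delta'$ and $H-\vt-\vt'=b_+$.
Set $\zeta\coloneqq\varpi(a_{-\vt})\zeta_T(k_1)$ and $\zeta'\coloneqq\varpi^\dagger(a_{\vt'})\zeta'_{T'}(k_2)$.
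For $u\ge0$,
\[
g(u)\coloneqq(T\otimes T')v_{H+u\omega_i}=\langle\varpi(a_{-Y})\zeta,\zeta'\rangle,\qquad Y\coloneqq b_++u\omega_i.
\]
Let $q\coloneqq\e^{-\vt}$ and $q'\coloneqq\e^{-\vt'}$.
As $|\delta-\vt|\le|b_-|$, the preceding paragraphs show that, for each monomial $D$ in the $N_j^q$, the $L^2(K)$ norm of $\|\varpi(D)\zeta\|_{-l}$ is $O(t^{-C}\e^{C|b_-|}\e^{(\lambda-\rho)(\delta)}c_\delta)$.
The corresponding statement holds for $\zeta'$.
On taking commutators and increasing $l$, we see that these bounds persist when fixed elements of $U(\fr g)$ are applied to $\zeta$ and $\zeta'$.

We now use an argument of Casselman and Osborne \cite{CO}.
Let $\fr l$ be the centraliser of $\omega_i$, and let $\fr u$ be the sum of the $\fr g_\beta$ with $\beta(\omega_i)>0$.
The centre $Z(\fr l)$ of $U(\fr l)$ is a finite module over $Z(\fr g)$, via a homomorphism that is congruent to the inclusion modulo $\fr uU(\fr g)$.
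The quotient of $Z(\fr l)$ by the ideal generated by the kernel of the infinitesimal character is therefore finite-dimensional.
Let $P$ be the minimal polynomial of $\omega_i$ in this quotient.
Then
\[
\varpi(P(\omega_i))=\sum_j\varpi(X_j)\varpi(D_j),
\]
where the $X_j$ are root vectors in $\fr u$ and $D_j\in U(\fr g)$.
If the infinitesimal character is regular, the quotient embeds in the algebra of functions on a free Weyl group orbit, so $P$ has simple roots.

Moving $X_j$ to the left of $\varpi(a_{-Y})$ produces a factor at most $\e^{-b_i}$.
Hence, by Lemma~\ref{lem:pairing}, for bounded $u$,
\[
\|P(-\partial_u)g(u)\|_2\lesssim t^{-C}\,\e^{(\lambda-\rho)(H)}(1+|b|)^C\,\e^{C|b_-|-b_i}\,c_\delta c'_{\delta'}.
\]
Let $p_i$ be the minimal polynomial of the unit translation on the space of functions $\e^{(\rho-\lambda)(\omega_i)u}g_0(u)$, where $P(-\partial_u)g_0=0$.
It has simple roots if $P$ does.
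By variation of constants, the smoothed version of $p_i(\mathsf E_i)V(H)$ is bounded by a multiple of $\e^{(\rho-\lambda)(H)}$ times the last right hand side.
We add \eqref{eq:error}, and take $t=t_1\e^{-\eps'b_i}$, with $\eps'$ small.
\end{proof}

\subsection{Removing the polynomial}
The next lemma upgrades a qualitative bound for approximate solutions of the difference equations to a uniform one.

\begin{lemma}\label{lem:extrapolation}
Given monic polynomials $p_i$ and positive numbers $\eps$ and $C$, there is $\eps_0>0$ with the following property.
Let $\psi$ satisfy \eqref{eq:psi}, and let $J\subseteq\{1,\dots,r\}$.
Let $f$ be a function from $\N^J\subseteq\N^r$ to a Hilbert space such that
\[
\|f(n)\|\le(1+|n|)^C,\qquad\|p_i(\mathsf E_i)f(n)\|\le\e^{-\eps n_i}(1+|n|)^C\qquad\forall n\in\N^J\quad\forall i\in J.
\]
If $\|f\|/\psi$ is bounded, then $\|f\|\lesssim\psi$, with a constant independent of $f$.
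If the $p_i$ have simple roots, then in any case $\|f\|\lesssim1$.
\end{lemma}

\begin{proof}
We may suppose that $f$ is scalar-valued.
The series $F(z)\coloneqq\sum f(n)z^n$ converges in the unit polydisc.
Let $\tilde p_i$ be the reciprocal polynomial of $p_i$.
The hypothesis, applied with the index $i$ for which $n_i$ is largest, shows that the coefficients of $F(z)\prod\tilde p_i(z_i)$ decay exponentially.
So this product is holomorphic and uniformly bounded on the closed polydisc of some radius $\e^{\eps_0}>1$.
We choose $\eps_0$ so that no $\tilde p_i$ vanishes where $1<|z_i|\le\e^{\eps_0}$.

The linear factors of the $\tilde p_i$ whose zeros are not on the unit circle may now be divided out, because $F$ is holomorphic in the unit polydisc.
Expanding in partial fractions in each variable, we obtain
\[
f=\sum_{I\subseteq J}f_I.
\]
Here, writing $n=(n_I,n_{I^c})$, the function $f_I(\cdot,n_{I^c})$ belongs to a fixed finite-dimensional space $\cE_I$ of exponential polynomials with unimodular bases, and has norm $O(\e^{-\eps_0|n_{I^c}|})$ in that space.
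Such decompositions are unique, since a nonzero exponential polynomial of this kind cannot tend to zero.
If the $p_i$ have simple roots, the elements of $\cE_I$ are bounded, and the last assertion follows.

Let $\cE_I^\psi$ be the subspace of $\cE_I$ of functions that are $O(\psi(\cdot,0))$.
All norms on this subspace are equivalent.
So, if $f_I(\cdot,n_{I^c})\in\cE_I^\psi$, then by \eqref{eq:psi},
\[
|f_I(n)|\lesssim\e^{-\eps_0|n_{I^c}|}\psi(n_I,0)\lesssim\psi(n),
\]
with constants independent of $f$.
It therefore suffices to prove that $f_{I'}(\cdot,n_{I^c})\in\cE_I^\psi$ for all $I'\supseteq I$ and all $n_{I^c}$.

We use induction on $|I|$, the case where $I$ is empty being trivial.
Fix $n_{I^c}$, and let constants depend on it and on $f$.
If $I'\not\supseteq I$, the inductive hypothesis for $I'\cap I$ and the argument just given show that $f_{I'}(n_I,n_{I^c})=O(\psi(n_I,0))$.
The same bound holds for $f$, by hypothesis and \eqref{eq:psi}.
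Hence $\sum_{I'\supseteq I}f_{I'}(\cdot,n_{I^c})\in\cE_I^\psi$ for every $n_{I^c}$.
Pass to the quotient $\cE_I/\cE_I^\psi$.
By uniqueness of the decomposition in the variables $n_{I^c}$, each summand lies in $\cE_I^\psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Fix $H$, $\delta$ and $\delta'$.
Set $J\coloneqq\{i:b_i\ge0\}$ and $n^0\coloneqq(\lfloor b\rfloor-1)_+\in\N^J$, and define
\[
f(n)\coloneqq V(H-n^0+n)\qquad\forall n\in\N^J.
\]
We have $d(H-n^0+n)\ge d(H)$.
The negative part of $b-n^0+n$ is $b_-$, and its $i$th coordinate lies in $[n_i,n_i+2]$ when $i\in J$.
Proposition~\ref{prop:apriori} bounds both $f$ and $p_i(\mathsf E_i)f$.
For the latter, we take a weighted geometric mean with the bound of Lemma~\ref{lem:difference}, giving that bound a small weight.
We conclude that $f$, divided by a fixed multiple of $d(H)^{-\kappa}\e^{-\eps|b_-|}c_\delta c'_{\delta'}$, satisfies the two inequalities of Lemma~\ref{lem:extrapolation}.

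Since $\xi$ and $\eta$ are $K$-finite, $v_H$ takes values in a finite-dimensional space, and its coordinates are $K$-finite matrix coefficients evaluated at $a_{-H}$.
So either $\|f\|/\psi$ is bounded, or $\psi=1$ and the $p_i$ have simple roots.
In both cases,
\[
\|V(H)\|_2=\|f(n^0)\|_2\lesssim d(H)^{-\kappa}\,\e^{-\eps|b_-|}\,\psi(n^0)\,c_\delta c'_{\delta'},
\]
and $\psi(n^0)\lesssim\psi(b_+)$.
Finally, $\|v_H\|_2^2\asymp\sum\|(T_\delta\otimes T_{\delta'})v_H\|_2^2$, by Lemma~\ref{lem:LP} in each variable.
The proposition follows, after decreasing $\eps_0$ if necessary.
\end{proof}

\subsection{Optimality}
If $u$ is $K$-finite, then $|u|\le C(u)\,\cA u$, so the hypothesis of Theorem~\ref{thm:main} is necessary for \eqref{eq:basic}.
For tempered representations, the restriction to nondecreasing weights is necessary too, and the theorem gives the true size of $\Phi_\pi$.
To state this, let $\Theta_\pi(Y)$ be the supremum of $|\langle\pi(a_Y)\xi,\eta\rangle|$ over smooth vectors whose Sobolev norms of order $\dim K$ are at most $1$, and define
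\[
\psi_\pi(H)\coloneqq\sup_{0\le Y\le H}\e^{\rho(Y)}\Theta_\pi(Y).
\]

\begin{theorem}\label{thm:sharp}
Let $\pi$ be irreducible and tempered, and let $\kappa>0$.
Then
\[
\e^{-\rho(H)}\psi_\pi(H)\lesssim\Phi_\pi(H)\lesssim d(H)^{-\kappa}\,\e^{-\rho(H)}\psi_\pi(H)\qquad\forall H\ge0.
\]
If the infinitesimal character is regular, then $\psi_\pi$ may be replaced by $1$ on both sides.
\end{theorem}

\begin{proof}
Compact subsets of $G$ act boundedly on the Sobolev spaces, so $\psi_\pi$ is a weight.
The upper bounds are therefore instances of Theorem~\ref{thm:main}.

For the lower bound, take $0\le Y\le H$, and set $\delta\coloneqq H-Y$ and $q\coloneqq\e^{-\delta}$.
For $X$ in a fixed small ball of $\fr k^q$ and $k\in K$, set
\[
f(X,k)\coloneqq\langle\pi(ka_{-Y}\exp X)\xi,\eta\rangle
=\bigl\langle\pi\bigl(ka_{-H}\exp(\Ad(a_\delta)X)\bigr)\pi(a_\delta)\xi,\eta\bigr\rangle.
\]
The map $\Ad(a_\delta)\colon\fr k^q\to\fr k$ is uniformly bounded, and its determinant is comparable to $\e^{-2\rho(\delta)}$.
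Hence $\|f\|_2\lesssim\e^{\rho(\delta)}\Phi_\pi(H)\|\xi\|\,\|\eta\|$.
The invariant derivatives of $f$ have the same form, with derivatives of $\xi$ and $\eta$ in place of these vectors.
The Sobolev inequality in each variable, which is uniform in $q$, gives $\Theta_\pi(-Y)\lesssim\e^{\rho(H-Y)}\Phi_\pi(H)$.
Since $\Theta_\pi(-Y)=\Theta_\pi(Y)$ and $\psi_\pi\ge\Theta_\pi(0)>0$, both lower bounds follow.
\end{proof}

\begin{remark}
We expect Theorem~\ref{thm:main} to hold with $\kappa=0$ for every $G$, but we have not proved this.
The factor $d(H)$ enters only through $h_1$ in Lemma~\ref{lem:gain}.
It cannot be removed from Proposition~\ref{prop:apriori}: for $\mathrm{SL}(2,\R)$, the diagonal coefficients of the $K$-types equal $1$ at the identity, so there is no decay in the frequency when $H=0$.
\end{remark}

\section{Asymptotic Schur orthogonality}
Fix a $K$-invariant norm on $\fr g$, and let $G_t$ be the set of $g\in G$ such that $\|\Ad(g^{\pm1})\|<\e^t$.
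The following result is \cite[Conjecture~1.2]{KYD} for $G$; as shown there, the choice of norm is immaterial.

\begin{theorem}\label{thm:KYD}
Let $\pi$ be irreducible and tempered.
There are $\mathbf d\in\N$ and $\mathbf f>0$ such that, for all $\xi_1,\xi_2,\eta_1,\eta_2\in\mathcal H_\pi$,
\[
\lim_{t\to\infty}\frac1{t^{\mathbf d}}\int_{G_t}\langle\pi(g)\xi_1,\eta_1\rangle\,\overline{\langle\pi(g)\xi_2,\eta_2\rangle}\dd g=\frac1{\mathbf f}\,\langle\xi_1,\xi_2\rangle\,\overline{\langle\eta_1,\eta_2\rangle}.
\]
\end{theorem}

\begin{proof}
For $K$-finite vectors, this is the main theorem of \cite{ALR}, which builds on \cite[Theorem~1.7]{KYD}.
By density, it suffices to show that
\begin{equation}\label{eq:ball}
\int_{G_t}|\langle\pi(g)\xi,\eta\rangle|^2\dd g\lesssim t^{\mathbf d}\qquad\forall t\ge1,
\end{equation}
uniformly for $K$-finite unit vectors $\xi$ and $\eta$.

Fix one nonzero $K$-finite coefficient $u_0=\langle\pi(\cdot)\xi_0,\eta_0\rangle$; then $\int_{G_t}|u_0|^2\lesssim t^{\mathbf d}$.
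Define $\mathbf c(g)\ge0$ by $g\in Ka_{-\mathbf c(g)}K$.
Take $\eps_0$ from Proposition~\ref{prop:main}, with $\kappa=\frac14$, and set
\[
\psi(H)^2\coloneqq\int_G\e^{-\eps_0|\mathbf c(g)-H|}\,|u_0(g)|^2\dd g.
\]
Then $\psi$ satisfies \eqref{eq:psi}, and the bound for $u_0$ implies that
\begin{equation}\label{eq:sum}
\sum_{n\in\N^r,\ |n|\le t}\psi(n)^2\lesssim t^{\mathbf d}\qquad\forall t\ge1.
\end{equation}

By irreducibility and admissibility, every $K$-finite vector has the form $\pi(\phi)\xi_0$, and also the form $\pi(\phi')\eta_0$, where $\phi,\phi'\in C_c(G)$.
So, for each $K$-finite coefficient $u$, there is a compact set $\mathcal U$ such that
\[
|u(a_{-H})|^2\le C(u)\int_{\mathcal U}\int_{\mathcal U}|u_0(g_2a_{-H}g_1)|^2\dd g_1\dd g_2.
\]
The image of $\mathrm dg_1\dd g_2$ is supported where $\mathbf c(g)-H$ is bounded.
Its density is at most the measure of $\mathcal U'\cap a_{-H}\mathcal U'a_H$, for a larger compact set $\mathcal U'$, and this is $O(\e^{-2\rho(H)})$.
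Thus $|u(a_{-H})|\le C(u)\,\e^{-\rho(H)}\psi(H)$, and Proposition~\ref{prop:main} applies, with $\lambda=0$ and $\cV=\mathcal H_\pi$.

In Cartan coordinates, Haar measure is dominated by $\e^{2\rho(H)}\dd k\dd H\dd k'$.
So the left hand side of \eqref{eq:ball} is at most a multiple of
\[
\sum_{\delta,\delta'}(c_\delta c'_{\delta'})^2\int_{H\ge0,\ |H|\le Ct}d(H)^{-1/2}\,\e^{-\eps_0|b_-|}\,\psi(b_+)^2\dd H.
\]
The integrals of $d^{-1/2}$ over the unit cubes of the chamber are uniformly bounded, and the other factors are essentially constant on such cubes.
As $|b_+|\le|H|$, it follows from \eqref{eq:sum} that each integral above is $O(t^{\mathbf d})$, uniformly in $\delta$ and $\delta'$.
This proves \eqref{eq:ball}.
\end{proof}

\end{document}
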